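\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\pgl}{\mathfrak{pgl}}
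\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Reeb chords on links of isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold's chord conjecture for the link of every isolated complex singularity, with a bound on the length of the chord that is independent of the Legendrian. The proof places the link in an auxiliary symplectisation where it becomes stably displaceable, and then counts discs modulo $2$ using the global Kuranishi charts of Hirschi and Hugtenburg.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
A Reeb chord of a Legendrian submanifold $\Lambda$ is a Reeb trajectory of positive length that starts and ends on $\Lambda$. The \emph{chord conjecture}, which goes back to Arnold \cite{Arn86}, holds for a closed cooriented contact manifold $(Y,\xi)$ if every closed Legendrian has a chord for every contact form defining $\xi$. Above dimension three it has been established only for special classes of manifolds.

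Several approaches are known. Mohnke \cite{Moh01} observed that a Legendrian without short chords sweeps out a Lagrangian in the symplectisation all of whose non-zero periods are large. Together with Chekanov's bound on the displacement energy \cite{Che98}, this proves the conjecture for the standard sphere and for boundaries of subcritical Stein domains. A second approach, through embedded contact homology, allowed Hutchings and Taubes \cite{HT11,HT13} to settle dimension three. A third line of work concerns cosphere bundles. Bro\'ci\'c, Cant and Shelukhin \cite{BCS25} treat conormal Legendrians, Guo and Zhou \cite{GZ26} treat $ST^*T^3$ and some other $5$-manifolds, and Bro\'ci\'c and Cant \cite{BC26} treat cosphere bundles of manifolds that admit a submersion from a product of spheres.

The work closest to ours is that of Shelukhin \cite{She26}, who relates the conjecture to orderability, that is, to positive loops of contactomorphisms. He proves it for Brieskorn manifolds and for many prequantisation spaces, and for relatively spin Legendrians in every prequantisation space. In all of these examples a periodic Reeb flow provides a positive loop.

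Brieskorn manifolds are the simplest \emph{links of isolated singularities}. If $V\subset\bC^N$ is a complex algebraic variety with an isolated singularity at $0$, its link is the intersection of $V$ with a small sphere, equipped with the contact structure of complex tangencies \cite{Var80}. Passing to general links raises two difficulties. First, a link need not carry a circle action, or even a positive loop; see \S\ref{subsec:cusps}. Second, the fillings at our disposal are resolutions, which contain holomorphic spheres of uncontrolled Chern number.

We resolve the first difficulty by a construction that exploits the \emph{local} circle actions around the components of the exceptional divisor. For the second we use the global Kuranishi charts for open stable maps of Hirschi and Hugtenburg \cite{HH25}, which extend the construction of \cite{AMS21} to curves with Lagrangian boundary.

\subsection{Main results}
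Our main theorem imposes no condition on the singularity, such as quasi-homogeneity or smoothability, and no condition on the topology of the Legendrian.

\begin{intthm}\label{thm:links}
Let $(Y,\xi)$ be the link of an isolated singularity of a complex algebraic variety, and let $\alpha$ be a contact form for $\xi$. There is a constant $C$ such that every non-empty closed Legendrian submanifold of $Y$ has a Reeb chord of length at most $C$.
\end{intthm}

\noindent
We only use that $Y$ is covered by open sets carrying commuting positive contact circle actions, which overlap in a controlled way. We call this a \emph{toroidal structure} (Definition~\ref{de:toroidal}). Write $(SY,\lambda)$ for the symplectisation.

\begin{intthm}\label{thm:periods}
Suppose $(Y,\xi)$ admits a toroidal structure. For every compact $K\subset SY$ there is a constant $C_K$ with the following property. If $L\subset K$ is a closed Lagrangian and all periods of $\lambda|_L$ lie in $A\bZ$, where $A>0$, then $A\le C_K$. Consequently, the conclusion of Theorem~\ref{thm:links} holds for $(Y,\xi)$.
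\end{intthm}

\noindent
The set $K$ need not be displaceable in $SY$, so Chekanov's theorem does not apply directly. The main new step is a change of ambient manifold. Recall that $K\subset M$ is \emph{stably displaceable} if $K\times S^1$ can be displaced by a compactly supported Hamiltonian isotopy of $M\times T^*S^1$.

\begin{intthm}\label{thm:displace}
Suppose $(Y,\xi)$ admits a toroidal structure with $m$ charts, and let $K\subset SY$ be compact. There are a closed, strongly fillable contact manifold $Y'$ and an embedding of a neighbourhood of $SY\times T^m\subset SY\times T^*T^m$ into $SY'$ which preserves the Liouville forms and under which $K\times T^m$ is stably displaceable in $SY'$.
\end{intthm}

\noindent
We obtain $SY'$ by a symplectic cut modelled on the deformation to the normal cone. Each local circle action supplies a local factor $\bC$ in $SY'$, in which one piece of $K\times T^m$ can be moved away from all the pieces. We assemble these local displacements by combining the commutator trick of \cite{EP93} with a Poisson commuting partition of unity, as in \cite{EP06}, and with the suspension of a Hamiltonian loop \cite{Pol01}. A related statement is McLean's theorem that normal crossing divisors are stably displaceable \cite{McL20}. It concerns thin neighbourhoods of a divisor, whereas $K$ must contain the hypersurface defined by an arbitrary contact form.

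The last ingredient is a version of the theorems of Gromov and Chekanov in which spheres that stay away from the Lagrangian play no role. We write $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$.

\begin{intthm}\label{thm:disc}
Let $L$ be a closed Lagrangian in a closed symplectic manifold $(X,\omega)$ and let $J$ be $\omega$-tame. If the time-one flow of $H$ displaces $L$, then there is a non-constant $J$-holomorphic curve of area at most $\|H\|$ which is either a disc with boundary on $L$ or a sphere meeting $L$.
\end{intthm}

\begin{remark}
For relatively spin $L$, statements of this kind belong to the theory of \cite{FOOO}. Our Lagrangians are built from arbitrary Legendrians, so the moduli spaces need not be orientable and we have to count modulo $2$. We do so by applying the transversality theorem of Bai and Xu \cite{BX22} to the charts of \cite{HH25}. Rabah \cite{Rab24,Rab26} has used such perturbations to construct Lagrangian Floer theory over the integers. We give a direct proof of the special case we need.
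\end{remark}

\subsection{Applications}
We describe two classes of examples. Neither is used in the proofs.

\subsubsection{Links without positive loops}\label{subsec:cusps}
Let $\mathfrak m$ be a lattice in a totally real number field of degree $n\geq2$, and let $\Gamma$ be a group of finite index in the totally positive units that preserves $\mathfrak m$. These data define a Hilbert modular cusp, an isolated singularity of dimension $n$. Its toric resolution \cite{AMRT} exhibits the symplectisation of the link as
\[
SY=(\bR^n/\mathfrak m\times\bR^n_{>0})/\Gamma,\qquad \lambda=\textstyle\sum_j p_j\,dx_j .
\]
This contact manifold has no positive loop of contactomorphisms. Indeed, $\pi_1(Y)=\mathfrak m\rtimes\Gamma$ has trivial centre, so such a loop has contractible orbits. It therefore lifts to a loop $\phi_\theta$ on $\bR^n/\mathfrak m\times\bR^n_{>0}\subset T^*T^n$, generated by homogeneous functions $h_\theta>0$. For a torus $T=\{p=\mathrm{const}\}$, the set
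\[
\bigl\{\bigl(\phi_\theta(x),\ \sqrt{h_\theta(\phi_\theta(x))/\pi}\;e^{-2\pi i\theta}\bigr)\ \big|\ x\in T,\ \theta\in\bR/\bZ\bigr\}\subset T^*T^n\times\bC
\]
is a displaceable closed Lagrangian that bounds no disc of positive area. This contradicts \cite{Gro85}. For $n\geq3$, Theorem~\ref{thm:links} thus covers manifolds that are accessible neither through \cite{HT13} nor through positive loops.

\subsubsection{Normal crossing divisors}
The proof of Proposition~\ref{prop:links-toroidal} uses only the symplectic model of a neighbourhood of the exceptional divisor. Hence Theorem~\ref{thm:periods} applies to the convex contact boundary of every compact symplectic normal crossing divisor with positive wrapping numbers in the sense of \cite{McL16}, algebraic or not. Our argument does not treat concave neighbourhoods, such as those of the divisor at infinity of an affine variety.

\section{Toroidal contact manifolds}\label{sec:toroidal}

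\noindent
Throughout, $(Y,\xi)$ is closed, connected and cooriented; a disconnected link is treated one component at a time. A contact form $\alpha$ identifies $SY$ with $(0,\infty)\times Y$ and $\lambda$ with $r\alpha$. For $U\subset Y$ we put $SU=(0,\infty)\times U$. \emph{Homogeneous} means homogeneous of degree one in $r$. Circles are $\bR/\bZ$, and $\iota_{X_H}\omega=-dH$, so that $\lambda(X_H)=H$ for homogeneous $H$.

\subsection{Local circle actions}

\begin{definition}\label{de:toroidal}
A \emph{toroidal structure} on $(Y,\xi)$ consists of an open cover $U_1,\dots,U_m$ of $Y$, positive homogeneous smooth functions $\mu_i$ on $SU_i$, and constants $w_i>0$ and $\delta\in(0,1]$, such that
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} for each non-empty set $I$ of indices, the $\mu_i$ with $i\in I$ generate a free action of the torus $T^I$ on $\bigcap_{i\in I}SU_i$;
\item\label{T2} if $\nu(x)=\min\{\mu_i(x)/w_i\mid x\in SU_i\}$, then each set
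\[\{x\in SU_i\mid\mu_i(x)\le(1+\delta)w_i\nu(x)\}\]
is closed in $SY$.
\end{enumerate}
\end{definition}

The function $\nu$ is upper semicontinuous because the $U_i$ are open. Suppose $x_k\to x$ and the minimum at every $x_k$ is attained by the index $i$. Then $x\in SU_i$ by \ref{T2}, so $\lim\nu(x_k)=\mu_i(x)/w_i\geq\nu(x)$. Hence $\nu$ is continuous. Define
\[
\hmu_i=\begin{cases}\min\{\mu_i,(1+\delta)w_i\nu\}&\text{on }SU_i,\\ (1+\delta)w_i\nu&\text{elsewhere,}\end{cases}
\qquad O_i=\{\hmu_i<(1+\delta)w_i\nu\}.
\]
By \ref{T2}, $\hmu_i$ is continuous on $SY$. It agrees with $\mu_i$ on the open set $O_i\subset SU_i$, and $\nu=\min_i\hmu_i/w_i$. By \ref{T1}, the functions $\nu$ and $\hmu_i$ are invariant under all the local actions.

We denote points of $SY\times T^*T^m$ by $(x,\theta,p)$. A function on $SY$ or on $SY\times T^*T^m$ is \emph{basic} if, near each point, it is a smooth function of the $p_a$ and of those $\mu_i$ with $x\in O_i$. Basic functions Poisson commute with each other and are invariant under the local actions.

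Put $\epsilon=\delta/10$. For $k\in\{0,1\}$, fix a smooth $b^k\colon(0,\infty)\to[0,1]$ that equals $1$ on $(0,1+k\epsilon]$ and vanishes on $[1+(k+1)\epsilon,\infty)$. Set
\begin{equation}\label{eq:bumps}
B_i^k=\prod_{j\neq i}b^k\Bigl(\frac{\hmu_i/w_i}{\hmu_j/w_j}\Bigr),\qquad \sigma=\sum_i B_i^0\,\hmu_i .
\end{equation}

\begin{lemma}\label{lem:basic}
The functions $B^k_i$ and $\sigma$ are basic, and $\sigma$ is positive and homogeneous. Moreover, $\sum_iB^0_i\geq1$, $\supp B_i^k\subset O_i$, and $B_i^1=1$ on $\supp B^0_i$.
\end{lemma}

\begin{proof}
If $\hmu_i/w_i>(1+2\epsilon)\nu$ at $x$, then $B^k_i$ vanishes near $x$. Otherwise $x\in O_i$, and every $j$ with $x\notin O_j$ satisfies $\hmu_j/w_j>\hmu_i/w_i$ at $x$. The factor belonging to such a $j$ equals $1$ near $x$. Thus $B_i^k$ and $\sigma$ are basic. If $i$ attains the minimum $\nu(x)$, then $B_i^0(x)=1$. The remaining claims follow from the choice of $b^0$ and $b^1$.
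\end{proof}

\subsection{Links}
We use the following normal form, obtained from a resolution of the singularity by deforming the symplectic structure near the exceptional divisor. See also \cite{FMZ18} for the existence of the tubular neighbourhoods.

\begin{theorem}[{McLean \cite[\S5]{McL16}}]\label{thm:mclean}
Let $(Y,\xi)$ be the link of an isolated singularity. There are a symplectic manifold $(V,\omega)$, a compact normal crossing divisor $E=E_1\cup\dots\cup E_m\subset V$ and a primitive $\lambda$ of $\omega$ on $V\setminus E$ with the following properties.
\begin{enumerate}[a)]
\item Each $E_i$ has a tubular neighbourhood $V_i$ with a squared radius function $\rho_i\colon V_i\to[0,\rho_*)$. Each intersection $\bigcap_{i\in I}V_i$ is a polydisc bundle with structure group $T^I$, on which the $\rho_i$, $i\in I$, generate the fibrewise rotations $\partial_{\vartheta_i}$.
\item On the fibres, $\lambda$ restricts to $\sum_{i\in I}(\rho_i+w_i)\,d\vartheta_i$, with constants $w_i>0$.
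\item Let $g$ increase from $0$ to $1$ on $[0,\rho_*/2]$, with $g(\rho)=\rho$ near $0$ and $g=1$ afterwards. For large $c$, the hypersurface $Y_c=\{\sum_i\log g(\rho_i)=-c\}$ with the contact form $\lambda|_{Y_c}$ is contactomorphic to $(Y,\xi)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:links-toroidal}
The link of an isolated singularity admits a toroidal structure.
\end{proposition}

\begin{proof}
Since $\lambda(\partial_{\vartheta_i})=\rho_i+w_i$, Cartan's formula shows that $\partial_{\vartheta_i}$ preserves $\lambda$. It also preserves all $\rho_j$. Hence it acts on $U_i=Y_c\cap V_i$ by strict contactomorphisms, with contact Hamiltonian $\rho_i+w_i$. Let $\mu_i$ be the homogeneous extension of this function. As $Y_c$ is disjoint from $E$, the actions satisfy \ref{T1}.

On $Y_c$ we have $\nu=1+\min_j\rho_j/w_j$, which tends to $1$ uniformly as $c\to\infty$. For large $c$ and small $\delta$, the inequality $\mu_i\le(1+\delta)w_i\nu$ on $Y_c$ therefore forces $\rho_i<\rho_*/2$. The sets $\{\rho_i\le\rho_*/2\}$ are compact. It follows that $\nu$ is locally a minimum of continuous functions, and then that \ref{T2} holds.
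\end{proof}

\section{Cuts and stable displacement}\label{sec:cuts}

\noindent
In this section we prove Theorem~\ref{thm:displace}. We construct $Y'$ in \S\ref{subsec:cone}, fill it in \S\ref{subsec:filling}, and displace $K\times T^m$ in \S\ref{subsec:displacement}. Fix a toroidal structure on $Y$ and a compact set $K\subset SY$.

\subsection{Cutting along a polyhedron}
Equip $X_0=SY\times T^*T^m$ with the Liouville form $\lambda_0=\lambda+\sum_ap_a\,d\theta_a$ and the continuous map
\[
\Phi=(\hmu_1,\dots,\hmu_m,p_1,\dots,p_m)\colon X_0\to\bR^m\times\bR^m .
\]
Let $(u,p)$ be the coordinates on the target, and write $\nu(u)=\min_iu_i/w_i$.

\begin{construction}\label{con:cut}
Let $P\subset\bR^m\times\bR^m$ be defined by finitely many inequalities $\ell\geq0$, where each $\ell$ is affine with primitive integral linear part. Call $P$ \emph{admissible} if the following holds at every point $(u,p)\in P$ with $u\in\bR_{>0}^m$. The linear parts of those $\ell$ that vanish at $(u,p)$
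\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} extend to a basis of $\bZ^{2m}$, and
\item\label{A2} involve the coordinate $u_i$ only if $u_i/w_i<(1+\delta)\nu(u)$.
\end{enumerate}
Let $y\in\Phi^{-1}(P)$ and let $\ell_1,\dots,\ell_k$ be the functions vanishing at $\Phi(y)$. By \ref{A2}, the $\ell_j\circ\Phi$ are smooth on an invariant neighbourhood $\Omega$ of $y$. By \ref{T1} and \ref{A1}, they generate a free action of $T^k$ there. We define $X_P$ by collapsing, for every $y$, the $T^k$-orbit through $y$ to a point.

Near $y$, the space $X_P$ is the symplectic reduction of $\Omega\times\bC^k$ at the level $\{\ell_j\circ\Phi=\pi|z_j|^2\}$; this is the symplectic cut of \cite{Ler95}. Cutting along a function that is everywhere positive changes nothing, so these local models fit together to make $X_P$ a symplectic manifold. Basic functions descend to Poisson commuting smooth functions on $X_P$. If all $\ell$ are linear, then $\lambda_0$ and its Liouville flow descend as well \cite{Ler01}.
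\end{construction}

\subsection{The auxiliary contact manifold}\label{subsec:cone}
Choose compactly supported smooth functions $\zeta^0,\zeta^1\colon(0,\infty)\to[0,1]$ with $\zeta^0=1$ near $\sigma(K)$ and $\zeta^1=1$ on $\supp\zeta^0$. Put
\[
\beta_i=\zeta^1(\sigma)\,B^1_i .
\]
This is a compactly supported basic function on $SY$.

Next we choose $2m^2$ distinct primes $k^\pm_{ai}$, for $1\le a,i\le m$. By the prime number theorem, for large $Q$ we can arrange that
\begin{equation}\label{eq:lower-primes}
Q\le k^+_{aa}w_a\le(1+\epsilon)Q,\qquad(1+4\epsilon)Q\le k^+_{ai}w_i\le(1+5\epsilon)Q\quad(i\neq a).
\end{equation}
Set $c=1+\max_i\max_{\supp\beta_i}k^+_{ii}\hmu_i$. For a much larger $Q'$ we can then arrange that
\begin{equation}\label{eq:upper-primes}
Q'\le k^-_{ai}w_i\le(1+5\epsilon)Q',\qquad Q'\nu>4c\ \text{ on }\supp\zeta^1(\sigma).
\end{equation}
Let $P_0$ be the cone defined by the inequalities
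\[
\ell^\pm_{ai}=k^\pm_{ai}u_i\pm p_a\geq0,\qquad 1\le a,i\le m .
\]

\begin{lemma}\label{lem:admissible}
The cone $P_0$ is admissible.
\end{lemma}

\begin{proof}
Fix $(u,p)\in P_0$ with $u\in\bR^m_{>0}$. If $\ell^\pm_{ai}$ vanishes there, then $k^\pm_{ai}u_i\le k^\pm_{aj}u_j$ for all $j$. By \eqref{eq:lower-primes} and \eqref{eq:upper-primes}, this gives $u_i/w_i\le(1+5\epsilon)\nu(u)$, which proves \ref{A2}.

The sum $\ell^+_{ai}+\ell^-_{aj}$ is positive, so for each $a$ only functions of one sign can vanish. Form the bipartite graph with an edge from $a$ to $i$ whenever $\ell^\pm_{ai}$ vanishes. Along such an edge, $|p_a|=k^\pm_{ai}u_i$. A cycle would give an equality between two products of distinct primes, so the graph is a forest.

For \ref{A1}, it suffices to show that the vanishing functions are linearly independent modulo every prime $q$. Suppose there is a non-trivial relation. The edges with non-zero coefficient form a forest, which has at least two leaves. A leaf cannot be a vertex $a$, since then $p_a$ would occur in exactly one term, with coefficient $\pm1$. If a leaf is a vertex $i$, the prime on its edge must be $q$. Two such leaves lie on different edges, contradicting the distinctness of the primes.
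\end{proof}

Let $\lambda'$ be the Liouville form on $X_{P_0}$. The function $\sigma$ descends to $X_{P_0}$, where it is positive and homogeneous. Its level sets are compact, because $|p|$ is bounded by a multiple of $\sigma$. Hence
\[
X_{P_0}=SY',\qquad Y'=\{\sigma=1\},
\]
for a closed contact manifold $Y'$. No $\ell^\pm_{ai}$ vanishes on $\{p=0\}$, so a neighbourhood of $SY\times T^m$ embeds in $SY'$, and $\lambda'$ pulls back to $\lambda_0$.

\subsection{A filling}\label{subsec:filling}

\begin{proposition}\label{prop:filling}
The contact manifold $Y'$ is strongly fillable.
\end{proposition}

\begin{proof}
For $c_i\in(0,\epsilon)$, let
\[
P_1=P_0\cap\{u_i\geq(1+c_i)w_i\ \text{for all }i\}.
\]
This polyhedron contains no line, and $\nu\geq1$ on it. By Lemma~\ref{lem:admissible}, $P_0$ is simple on $\{u\in\bR^m_{>0}\}$. Thus $P_1$ is simple for generic $c_i$. Call a face of $P_1$ \emph{singular} if \ref{A1} fails on its interior. By the same lemma, every singular face lies in a hyperplane $\{u_j=(1+c_j)w_j\}$.

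The simplicial normal fan of $P_1$ can be made smooth by finitely many star subdivisions, each centred at a new ray in a non-smooth cone; smooth cones are left unchanged \cite[Theorem~11.1.9]{CLS11}. A star subdivision corresponds to truncating a face to an arbitrarily small depth. We thus obtain a polyhedron $P_2\subset P_1$ that satisfies \ref{A1} everywhere and is cut out of $P_1$ by inequalities $\ell_F\geq d_F$. Here $F$ is a singular face of $P_1$, the function $\ell_F$ is a combination, with positive coefficients, of the defining functions of $P_1$ that vanish on $F$, and $0<d_F\le d$ with $d$ as small as we like.

On $P_1\cap\{\ell_F\le d_F\}$, each defining function that vanishes on $F$ is $O(d)$. If this function is $u_i-(1+c_i)w_i$, then
\[u_i/w_i\le1+\epsilon+O(d).\]
If it is $\ell^\pm_{ai}$, we compare it with $\ell^\pm_{aj}\geq0$ for an index $j$ attaining $\nu$, and find
\[u_i/w_i\le(1+5\epsilon)\nu+O(d).\]
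As $\nu\geq1$, in both cases $u_i/w_i<(1+\delta)\nu$ for small $d$. So the new facets satisfy \ref{A2}. The same estimates with $d=0$ cover the old facets. Hence $P_2$ is admissible.

At least one function of the first kind vanishes on each singular face $F$. Therefore $P_2$ and $P_0$ agree on $\{\nu\geq2\}$. It follows that $X_{P_2}$ and $SY'$ agree where $\sigma$ is large. Since $\nu\geq1$ on $X_{P_2}$, the set $\{\sigma\le R\}\subset X_{P_2}$ is compact, and for large $R$ it is a strong filling of $Y'$.
\end{proof}

\subsection{Displacement}\label{subsec:displacement}
We first show how to combine displacements of commuting pieces.

\begin{lemma}\label{lem:commutator}
Let $M$ be a connected non-compact symplectic manifold and $K'\subset M$ a compact set. Let $\chi_1,\dots,\chi_m$ be compactly supported, Poisson commuting functions with $\sum_i\chi_i=1$ near $K'$, and put $S=\bigcup_i\supp\chi_i$. Suppose there are compactly supported Hamiltonian diffeomorphisms $g_i$ with $g_i(\supp\chi_i)\cap S=\emptyset$. Then $K'$ is stably displaceable.
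\end{lemma}

\begin{proof}
Let $g_i^t$ be the flow of a compactly supported Hamiltonian $G_i$, with $g_i^1=g_i$. Put $C=2\sum_i\max|G_i|$, fix $N>C$, and let $f_i^s$ be the flow of $N\chi_i$. Consider
\[
\Psi(s,t)=\prod_{i=1}^m f_i^s\,g_i^t\,f_i^{-s}\,(g_i^t)^{-1},\qquad (s,t)\in[0,1]^2 .
\]
This is the identity when $s=0$ or $t=0$. We examine the other two sides of the square.

The path $t\mapsto\Psi(1,t)$ is a product of conjugates of the paths $(g_i^t)^{\pm1}$ by fixed diffeomorphisms. Its Hamiltonian is therefore bounded by $C$ in absolute value.

In the path $s\mapsto\Psi(s,1)$, the factors $g_if_i^{-s}g_i^{-1}$ are supported away from $S$ and so commute with every $f_j^s$. Since the $\chi_i$ commute, this path is the flow of $N\sum_i\chi_i$ composed with an isotopy supported away from $S$. Thus it fixes $K'$, and its Hamiltonian equals $N$ near $K'$.

Let $\gamma\colon[0,1]\to[0,1]^2$ run monotonically along these two sides, from $(0,1)$ through $(1,1)$ to $(1,0)$, and be stationary near the three corners. Then
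\[\phi_{v,\theta}=\Psi(v\gamma(\theta)),\qquad v\in[0,1],\]
is a smooth family of loops with $\phi_{0,\theta}=\mathrm{id}$. Let $F_{v,\theta}$ be the compactly supported Hamiltonian generating $\theta\mapsto\phi_{v,\theta}$. The two preceding paragraphs give a smooth function $\kappa$ on $S^1$ with
\[
F_{1,\theta}(\phi_{1,\theta}(x))\geq\kappa(\theta)\quad\text{for }x\in K',\qquad\int_0^1\kappa\,d\theta=N-C .
\]
The suspensions
\[
(x,\theta,p)\mapsto\bigl(\phi_{v,\theta}(x),\ \theta,\ p-F_{v,\theta}(\phi_{v,\theta}(x))\bigr)
\]
form a Hamiltonian isotopy of $M\times T^*S^1$, generated by the Hamiltonian of $v\mapsto\phi_{v,\theta}$. At $v=1$ it takes $K'\times S^1$ into $\{p\le-\kappa(\theta)\}$. Translating by the exact form $(\kappa-N+C)\,d\theta$ takes this set into $\{p\le C-N\}$, which is disjoint from $\{p=0\}$. Finally, we cut off both isotopies outside a compact set.
\end{proof}

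\begin{proof}[Proof of Theorem~\ref{thm:displace}]
It remains to apply Lemma~\ref{lem:commutator} to $K'=K\times T^m\subset SY'$.

\smallskip\noindent\textbf{Step 1: the partition of unity.}
Let $\zeta\colon\bR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\tfrac12]$ and to $0$ on $[1,\infty)$. The functions
\[
\chi_i=\zeta^0(\sigma)\,\frac{B^0_i}{\sum_jB_j^0}\,\prod_a\zeta(p_a)
\]
are basic. They descend to compactly supported, Poisson commuting functions on $SY'$ whose sum is $1$ near $K\times T^m$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:supports}
\supp\chi_i\subset\{\beta_i=1\}\cap\{p_a\le1\text{ for all }a\}.
\end{equation}

\smallskip\noindent\textbf{Step 2: a local factor $\bC$.}
Fix $i$, abbreviate $k=k^+_{ii}$, and consider the invariant open set
\[
O_i'=\{x\in O_i\mid k\hmu_i<k^+_{ij}\hmu_j\text{ for all }j\neq i\}.
\]
On $\supp\beta_i$ we have $\hmu_i/w_i\le(1+2\epsilon)\hmu_j/w_j$ for all $j$. Since $(1+\epsilon)(1+2\epsilon)<1+4\epsilon$, the inequalities \eqref{eq:lower-primes} give $\supp\beta_i\subset O_i'$.

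Let $X_i$ be obtained from $O'_i\times T^*T^{m-1}$, with the $i$th factor omitted, by cutting along all $\ell^\pm_{aj}$ with $a\neq i$. The flow $\psi_t$ of $\mu_i$ descends to $X_i$. Over $O_i'$, the only function $\ell^+_{ij}$ that can vanish is $\ell^+_{ii}=k\mu_i+p_i$. For $z=|z|e^{2\pi\sqrt{-1}\,\theta_i}$, consider the map
\[
X_i\times(\bC\setminus0)\to X_i\times T^*S^1,\qquad(y,z)\mapsto\bigl(\psi_{k\theta_i}(y),\ \theta_i,\ \pi|z|^2-k\mu_i(y)\bigr).
\]
It pulls the Liouville form back to the sum of the Liouville form of $X_i$ and $\pi|z|^2d\theta_i$. It also takes the rotation of $z$ to the flow of $\ell^+_{ii}$. Hence it extends over $z=0$ to a symplectic embedding
\begin{equation}\label{eq:chart}
\bigl\{(y,z)\in X_i\times\bC\ \big|\ \pi|z|^2<k\mu_i(y)+\min\nolimits_jk^-_{ij}\hmu_j(y)\bigr\}\hookrightarrow SY' .
\end{equation}
In this chart $p_i=\pi|z|^2-k\mu_i(y)$, and $\beta_i$ is a compactly supported function of $y$.

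\smallskip\noindent\textbf{Step 3: displacing one piece.}
Let $h_t$ be a Hamiltonian on $\bC$ that is supported in $\{\pi|z|^2<4c\}$ and whose time-one flow displaces $D=\{\pi|z|^2\le c\}$. By \eqref{eq:upper-primes}, the function $\beta_i(y)h_t(z)$ has compact support in the chart \eqref{eq:chart}. Let $g_i$ be its time-one flow on $SY'$.

On $\{\beta_i=1\}$ we have $d\beta_i=0$, so the flow fixes $y$ and moves $z$ by the flow of $h_t$. By \eqref{eq:supports}, \eqref{eq:upper-primes} and the definition of $c$, the support of $\chi_i$ lies in the subset $\{\beta_i=1\}\times D$ of the chart. On its image under $g_i$ we therefore have
\[p_i>c-k\mu_i\geq1.\]
By \eqref{eq:supports}, this image is disjoint from every $\supp\chi_j$, and Lemma~\ref{lem:commutator} applies.
\end{proof}

\section{Counting discs modulo $2$}\label{sec:discs}

\noindent
The filling of Proposition~\ref{prop:filling} may contain multiply covered spheres of negative Chern number. This section deals with them and proves Theorem~\ref{thm:disc}.

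Let $(X,\omega)$ be closed, let $L\subset X$ be a closed connected Lagrangian of dimension $n$, and let $J$ be tame. Fix a class $\beta$ of Maslov index $2$. Let $\Mbar$ be the moduli space of stable $J$-holomorphic discs in class $\beta$ with one boundary marked point. It has virtual dimension $n$ and an evaluation map $\ev\colon\Mbar\to L$.

\begin{proposition}\label{prop:degree}
Suppose that
\begin{enumerate}[i)]
\item the domain of each element of $\Mbar$ has exactly one disc component;
\item there is a non-empty open set $O\subset L$ such that $\ev^{-1}(O)$ consists of regular embedded discs without sphere components and is mapped homeomorphically onto $O$.
\end{enumerate}
Then $\ev$ is surjective.
\end{proposition}

\subsection{The global Kuranishi chart}
We recall the case of discs from \cite[\S2.1, \S2.2, \S2.4 and Appendix~C.3]{HH25}. By hypothesis i) we may discard the boundary of the chart, which is the locus of domains with a boundary node.

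\begin{theorem}[Hirschi--Hugtenburg]\label{thm:HH}
There is a global Kuranishi chart $(G,\cT,\cE,s)$ for $\Mbar$ of virtual dimension $n$. That is, $\Mbar=s^{-1}(0)/G$, and the stabilisers are the automorphism groups of the stable maps. It has the following properties.
\begin{enumerate}[a)]
\item The group is $G=\mathrm{PO}(N+1)\subset\cG=\mathrm{PGL}_\bR(N+1)$. The space $\cT$ maps to the smooth manifold $\cB$ of framed marked domains, that is, of holomorphic maps $\iota\colon(\Sigma,\partial\Sigma)\to(\bC P^N,\bR P^N)$ whose complex double is a non-degenerate embedding of degree $N$.
\item A point of $\cT$ is a triple $(\iota,u,\eta)$ with $\bar\partial_Ju+\langle\eta\rangle\circ d\iota=0$, where $\eta$ lies in the fibre of a $G$-vector bundle $\cH$. The map $\cT\to\cB$ is a topological submersion with smooth fibres. Its vertical tangent space $T_{\cT/\cB}$ is the kernel of the linearised equation, which is surjective. The map $\ev$ extends continuously to $\cT$.
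\item We have $\cE=\cH\oplus\mathfrak p$, where $\pgl_\bR=\mathfrak g\oplus\mathfrak p$ is the polar decomposition, and $s=(\eta,\vartheta)$. On the $\cG$-orbit of framings of a fixed $J$-holomorphic map, $\vartheta$ is a positive combination of maps $g\mapsto\exp^{-1}(gq_j)$, with $q_j\in\cG/G$.
\item After shrinking and stabilising by a representation of $G$, the space $\cT$ has a $G$-invariant smooth structure for which $\cT\to\cB$ is a submersion. This does not change the smooth structure of the fibres.
\end{enumerate}
\end{theorem}

In c) we use the continuous section of \cite{HH25} before its mollification; continuity is all we need. Put $Z=s^{-1}(0)$. An automorphism of a stable map has finite order and fixes the boundary marked point. By i), it follows that
\begin{equation}\label{eq:trivial-on-disc}
\text{\emph{for $z\in Z$, the stabiliser $G_z$ acts as the identity on the disc component.}}
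\end{equation}

\subsection{Normal complex structures}
The \emph{moving part} of a real representation of a finite group is the sum of its non-trivial irreducible subrepresentations. Call a real $G$-vector bundle $V$ over $Z$ \emph{normally complex} if it has a continuous invariant endomorphism which, for every $z$, has no real eigenvalue on the moving part of $V_z$ under $G_z$. Complex $G$-bundles are normally complex, as are bundles on which all stabilisers act trivially. So are direct sums of normally complex bundles.

\begin{lemma}\label{lem:normally-complex}
The class $[T\cT]-[\mathfrak g]-[\cE]\in KO_G(Z)$ is a difference of normally complex bundles.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:HH}, the class is the sum of $[T_{\cT/\cB}]-[\cH]$ and $[T\cB]-[\pgl_\bR]$. We treat these in turn.

\smallskip\noindent\textbf{Step 1: the map.}
Let $D_t$, for $t\in[0,1]$, be the linear path from the linearised Cauchy--Riemann operator $D_u$ to its complex linear part. We choose a complex $G$-representation $F$, together with a continuous equivariant family of complex linear maps from $F$ to $(0,1)$-forms supported away from the nodes and the boundary, such that $D_t+F$ is surjective for all $t$ and all points of $Z$. This is possible by unique continuation, the Peter--Weyl theorem and compactness.

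By linear gluing at interior nodes (see \cite{AMS21} and \cite[Appendix~A]{HH25}), the kernels $\cK_t$ of $D_t+F$ form a $G$-vector bundle over $Z\times[0,1]$. Comparing both $T_{\cT/\cB}$ and $\cK_0$ with the kernel of $D_u+\cH+F$ gives
\[
[T_{\cT/\cB}]-[\cH]=[\cK_0]-[F]=[\cK_1]-[F].
\]
Define an invariant endomorphism $I$ of $\cK_1$ as the map $(\xi,f)\mapsto(J\xi,if)$ followed by the $L^2$-orthogonal projection to $\cK_1$. Here $\Sigma$ carries the area form pulled back by $\iota$.

If $(\xi,f)$ lies in the moving part, its average over $G_z$ is zero. By \eqref{eq:trivial-on-disc}, $\xi$ then vanishes on the disc component. Hence $J\xi$ satisfies the boundary condition, and $(J\xi,if)$ already lies in the moving part of $\cK_1$. Thus $I^2=-1$ on the moving part, and $\cK_1$ is normally complex.

\smallskip\noindent\textbf{Step 2: the domain.}
We compare $\cB$ with a complex manifold presenting the same deformations of sphere trees. Let $\cB'\to\cB$ be the bundle whose fibre consists of the holomorphic maps of degree one from $\Sigma$ to the closed upper half of $\bC P^1$ that send the marked point to $\infty$. It is a principal bundle for the affine group $\mathrm{Aff}^+(\bR)$. By \eqref{eq:trivial-on-disc}, the stabilisers act trivially on its fibres.

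Attaching the lower half of $\bC P^1$ turns $\Sigma$ into a closed curve $\widehat\Sigma$ of genus zero with a map of degree one to $\bC P^1$. Assign to the main component of $\widehat\Sigma$ the degree of the double of $\iota$ on the doubled disc, and to every other component twice the degree of $\iota$. These degrees are positive, add up to $N$, and are compatible with smoothing nodes. Let $\cB''$ be the space of points of $\cB'$ together with a non-degenerate embedding $\widehat\Sigma\to\bC P^N$ of this multidegree.

Let $\cB^\bC$ be the complex manifold of genus zero stable maps to $\bC P^1\times\bC P^N$ of bidegree $(1,N)$ whose second component is a non-degenerate embedding. In genus zero a line bundle is determined by its multidegree. Therefore $\cB''\to\cB'$ is a principal $\mathrm{PGL}_\bC(N+1)$-bundle, and $\cB''\to\cB^\bC$ is a principal $\cG$-bundle over an open subset. Both projections are smooth, since the complex gluing parameters of the interior nodes serve as coordinates in all three spaces. Hence, equivariantly for $G\times\mathrm{PU}(N+1)$,
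\begin{equation}\label{eq:two-presentations}
T\cB'\oplus\pgl_\bC\ \cong\ T\cB''\ \cong\ T\cB^\bC\oplus\pgl_\bR .
\end{equation}

The space $\mathrm{Aff}^+(\bR)\times\mathrm{PGL}_\bC(N+1)/\mathrm{PU}(N+1)$ is equivariantly contractible for each stabiliser. So there is a $G$-equivariant principal $\mathrm{PU}(N+1)$-bundle $Z''\to Z$ with an equivariant map $Z''\to\cB''$ covering $Z\to\cB$. Pulling back \eqref{eq:two-presentations} and descending to $Z$, we obtain
\[
[T\cB]-[\pgl_\bR]=[T\cB^\bC]-[\pgl_\bC]-[T_{\cB'/\cB}] .
\]
The first two bundles on the right are complex, and the stabilisers act trivially on the third.
\end{proof}

\subsection{The degree of the evaluation map}
A normal complex structure on an orbifold, or on an orbibundle, is a compatible family of complex structures on the moving parts for all subgroups of the isotropy groups. We need the following part of \cite[Theorem~1.1]{BX22}, which realises a proposal of Fukaya--Ono and Parker.

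\begin{theorem}[Bai--Xu]\label{thm:BX}
Let $\cU$ be an effective smooth orbifold without boundary and $\cE\to\cU$ a vector bundle, both with normal complex structures, and let $n=\dim\cU-\operatorname{rank}\cE$. Every continuous section can be $C^0$-approximated by a smooth section $s'$ with the following property. It is transverse to zero on the locus of trivial isotropy, and if $Z'$ is its zero set there, then $\overline{Z'}\setminus Z'$ is a locally finite union of smooth strata of dimension at most $n-2$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
We give $\cT$ the smooth structure of Theorem~\ref{thm:HH}~d).

\smallskip\noindent\textbf{Step 1: a normally complex chart.}
By Lemma~\ref{lem:normally-complex}, there are normally complex bundles $V$ and $V'$ and a $G$-bundle $W$ over $Z$ with
\[(T\cT/\mathfrak g)\oplus V'\oplus W\cong\cE\oplus V\oplus W.\]
Set $Q=V'\oplus W\oplus\cE\oplus W$. Then
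\[
(T\cT/\mathfrak g)\oplus Q\cong V\oplus(\cE\oplus W)\otimes\bC,\qquad\cE\oplus Q\cong V'\oplus(\cE\oplus W)\otimes\bC
\]
are both normally complex. Add a faithful complex representation of $G$ to $Q$, extend $Q$ smoothly to a neighbourhood of $Z$, and stabilise the chart by $Q$. The quotient of the new thickening by $G$ is an effective orbifold $\cU$.

The two endomorphisms can be extended to a neighbourhood of the zero locus and approximated by smooth invariant ones. By the slice theorem, having no real eigenvalue on the moving parts is an open condition, so it persists after shrinking $\cU$. On the moving part for any subgroup of an isotropy group, take the complex structure that acts by $\pm i$ on the generalised eigenspaces with eigenvalue in the upper, respectively lower, half-plane. These structures are compatible, because they come from a single endomorphism. So Theorem~\ref{thm:BX} applies. We keep the notation $\cE$, $s$ and $\ev$ for the stabilised chart.

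\smallskip\noindent\textbf{Step 2: the parity is constant.}
Shrink $\cU$ so that $|s|$ is bounded away from zero outside a compact set. Choose $s'$ as in Theorem~\ref{thm:BX} close to $s$, and a smooth map $\ev'\colon\cU\to L$ close to $\ev$. Then $\overline{Z'}$ is compact and close to $\Mbar$.

A generic path in $L$ joining two generic points avoids $\ev'(\overline{Z'}\setminus Z')$ and is transverse to $\ev'|_{Z'}$. Its preimage in $Z'$ is a compact $1$-manifold. Therefore the parity of $\#(Z'\cap{\ev'}^{-1}(y))$ is the same for all generic $y\in L$. If $\ev|_{\Mbar}$ misses a point, and the approximations are close enough, this number is even.

\smallskip\noindent\textbf{Step 3: the parity is odd.}
Let $y_0\in O$ and let $z_0\in\Mbar$ be its preimage. It is a manifold point of $\cU$. For $y$ close to $y_0$, the parity above is the local degree modulo $2$ of $(s,\ev)$ at $z_0$. Stabilisation does not affect this degree, so we compute it in the original chart.

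As $z_0$ is regular, $\eta$ is a fibrewise submersion near $z_0$. Its zero set modulo $G$ is a bundle over $\Mbar$ with fibre the symmetric space $\cG/G$. By Theorem~\ref{thm:HH}~c), on each fibre $\vartheta$ is, up to sign, the gradient of a positive combination of squared distance functions. Such a function is strictly convex, so $\vartheta$ has a single non-degenerate zero. Since $\ev$ is a homeomorphism on the base, the local degree is $\pm1$. By Step 2, $\ev$ is surjective.
\end{proof}

\subsection{Displaceable Lagrangians}
We use the perturbed equation of \cite{Oh97} and Gromov's graph construction. The parameter is absorbed into the target, so that a single chart suffices.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
We may assume that $L$ is connected and that $H_t=0$ for $t$ near $0$ and $1$. Suppose that no curve as in the statement exists.

Let $D\subset S^2$ be the closed upper hemisphere, and identify $D$ minus two boundary points with $\bR\times[0,1]$. Choose a smooth family of compactly supported functions $\rho_R\colon\bR\to[0,1]$, for $R\geq0$, which are non-decreasing on $(-\infty,0]$ and non-increasing on $[0,\infty)$. We require that $\rho_0=0$ and that $\rho_R=1$ on $[-R,R]$ for $R\geq1$. Solutions $u\colon(D,\partial D)\to(X,L)$ of
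\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-\rho_R(s)X_{H_t})=0
\end{equation}
satisfy
\begin{equation}\label{eq:energy}
E(u):=\iint|\partial_su|^2=\int u^*\omega+\iint\rho_R'(s)H_t(u)\ \le\ \int u^*\omega+\|H\| .
\end{equation}

For large $R_0$ there is no solution with $R=R_0$ and $E(u)\le\|H\|$. Otherwise, some $s\in[-R_0,R_0]$ would satisfy $\int_0^1|\partial_su(s,t)|^2dt\le\|H\|/2R_0$. By Gronwall's inequality, $u(s,1)\in L$ would then lie within $O(R_0^{-1/2})$ of $\phi^1_H(u(s,0))\in\phi^1_H(L)$.

Let $J_R$ be the almost complex structure on $X\times S^2$ that restricts to $J$ on the fibres, makes the projection to $S^2$ holomorphic, has the solutions of \eqref{eq:floer} as its holomorphic sections over $D$, and is a product outside $D$. Choose a smooth function $R(\tau)\geq0$ on $S^1$ that vanishes near $0$ and satisfies $R(\tfrac12)=R_0$. Let $T^2$ have coordinates $(\tau,\tau')$ and complex structure $j$, and set
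\[
\widehat X=X\times S^2\times T^2,\qquad\widehat L=L\times\partial D\times\{\tau'=0\},\qquad\widehat J=J_{R(\tau)}\oplus j .
\]
A product symplectic form tames $\widehat J$ if the area of $S^2$ is large enough. The class $\beta=[\mathrm{pt}\times D\times\mathrm{pt}]$ has Maslov index $2$. We apply Proposition~\ref{prop:degree} to it.

The projections to $S^2$ and $T^2$ are holomorphic. Hence a stable disc in class $\beta$ has constant projection to $T^2$, and exactly one of its components is non-constant in $S^2$. That component is the graph of a solution $u$ of \eqref{eq:floer}, and the others are $J$-holomorphic curves in $X$. The total $\omega$-area is zero, so \eqref{eq:energy} gives
\begin{equation}\label{eq:total}
E(u)+(\text{area of the other components})\le\|H\| .
\end{equation}

Suppose there is a second disc component. Take an outermost one. By stability, it is non-constant or has an interior node. In the second case, if it is constant, it leads to a non-constant sphere meeting $L$. Both possibilities contradict our assumption, in view of \eqref{eq:total}. This proves i).

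For $\tau$ near $0$, the structure $\widehat J$ is a product and all components have $\omega$-area zero. The stable discs are then precisely the discs $\mathrm{pt}\times D\times\mathrm{pt}$, which are regular. This proves ii). So $\ev$ is surjective. But there is no stable disc over $\tau=\frac12$, by \eqref{eq:total} and the choice of $R_0$. This is a contradiction.
\end{proof}

\section{Reeb chords}\label{sec:chords}

\noindent
We now combine Theorems~\ref{thm:displace} and~\ref{thm:disc}.

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
Let $Y'$ be given by Theorem~\ref{thm:displace}. Write $\lambda'=\sigma\alpha'$, where $\alpha'$ is a contact form on $Y'$. Let $H$ be a compactly supported Hamiltonian on $SY'\times T^*S^1$ that displaces $K\times T^m\times S^1$. It depends only on $K$, and we claim that $C_K=2\|H\|$ has the required property.

\smallskip\noindent\textbf{Step 1: a closed ambient manifold.}
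Choose $0<\sigma_0<\sigma_1$ such that $K\times T^m$ and the projection of $\supp H$ lie in $\{\sigma_0\le\sigma\le\sigma_1\}$. Fix a cylindrical almost complex structure $J'$ on $SY'$ adapted to $\alpha'$. By monotonicity and the scale invariance of $J'$, there is $c_0>0$ with the following property: a non-constant $J'$-holomorphic curve that meets $\{\sigma=R/2\}$ and has no boundary in $\{R/4\le\sigma\le R\}$ has area at least $c_0R$. Fix $R>8\sigma_1$ with $c_0R>\|H\|$.

Every closed contact manifold has a symplectic cap \cite{CE20,Laz20}, and $Y'$ has a strong filling. After rescaling, we attach these to the two ends of the neck $\{\sigma_0/4\le\sigma\le R\}$. This gives a closed symplectic manifold $X'$. Extend $J'$ from the neck to a tame structure on $X'$. Embed a large annulus in $T^*S^1$ as a non-contractible annulus in a torus $T^2$. Then $H$ extends by zero to $X'\times T^2$.

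\smallskip\noindent\textbf{Step 2: the bound on periods.}
Let $L\subset K$ have periods in $A\bZ$, and put $L'=L\times T^m$. The periods of $\lambda'|_{L'}$ also lie in $A\bZ$. Apply Theorem~\ref{thm:disc} to $L'\times S^1\subset X'\times T^2$, with the product almost complex structure. The resulting curve is constant in $T^2$. We thus obtain a non-constant $J'$-holomorphic map $u\colon\Sigma\to X'$ of area at most $\|H\|$, which is a disc with boundary on $L'$ or a sphere meeting $L'$. By the choice of $R$, it avoids $\{\sigma=R/2\}$ and hence the cap.

Choose a smooth function $f(\sigma)$ that vanishes near $\sigma_0/4$, equals $\sigma$ for $\sigma\geq3\sigma_0/4$, and satisfies $0\le f\le\sigma$ and $0\le f'\le2$. Extend $f\alpha'$ by zero over the filling. The form $d(f\alpha')$ equals $\omega$ near $L'$, and
\[0\le d(f\alpha')(v,J'v)\le2\,\omega(v,J'v)\]
for all tangent vectors $v$ away from the cap. Since $u$ is non-constant and meets $L'$,
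\[
0<\int_\Sigma u^*d(f\alpha')=\int_{\partial\Sigma}u^*\lambda'\le2\|H\| .
\]
Therefore $\Sigma$ is a disc, and the integral is a positive multiple of $A$. It follows that $A\le2\|H\|$.

\smallskip\noindent\textbf{Step 3: chords.}
This step is Mohnke's construction \cite{Moh01}. Let $\alpha$ be a contact form on $Y$ with Reeb flow $\phi_t$, and take $K=[\frac12,1]\times Y$. Suppose the closed Legendrian $\Lambda$ has no chord of length at most $T$. Then
\[
[\tfrac12,1]\times[0,T]\times\Lambda\to K,\qquad(r,t,x)\mapsto(r,\phi_t(x))
\]
is an embedding, and it pulls $\lambda$ back to $r\,dt$. Let $\gamma$ be an embedded circle in the rectangle $[\frac12,1]\times[0,T]$ enclosing area $T/4$. The image of $\gamma\times\Lambda$ is a closed Lagrangian in $K$ with periods in $\frac T4\bZ$. Hence $T\le4C_K$, so every non-empty closed Legendrian has a chord of length at most $4C_K+1$.
\end{proof}

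\begin{proof}[Proof of Theorem~\ref{thm:links}]
This follows from Proposition~\ref{prop:links-toroidal} and Theorem~\ref{thm:periods}.
\end{proof}

\begin{thebibliography}{AMRT10}

\bibitem[AMS21]{AMS21} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[Arn86]{Arn86} V.~I.~Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986).

\bibitem[AMRT10]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport and Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[BX22]{BX22} S.~Bai and G.~Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants}, arXiv:2201.02688.

\bibitem[BC26]{BC26} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

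\bibitem[BCS25]{BCS25} F.~Bro\'ci\'c, D.~Cant and E.~Shelukhin, \emph{The chord conjecture for conormal bundles}, Math. Ann. (2025).

\bibitem[Che98]{Che98} Yu.~V.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998).

\bibitem[CE20]{CE20} J.~Conway and J.~B.~Etnyre, \emph{Contact surgery and symplectic caps}, Bull. Lond. Math. Soc. \textbf{52} (2020).

\bibitem[CLS11]{CLS11} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, American Mathematical Society, 2011.

\bibitem[EP93]{EP93} Y.~Eliashberg and L.~Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. \textbf{4} (1993).

\bibitem[EP06]{EP06} M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006).

\bibitem[FMZ18]{FMZ18} M.~Farajzadeh Tehrani, M.~McLean and A.~Zinger, \emph{Normal crossings singularities for symplectic topology}, Adv. Math. \textbf{339} (2018).

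\bibitem[FOOO09]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, American Mathematical Society and International Press, 2009.

\bibitem[Gro85]{Gro85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[GZ26]{GZ26} K.~Guo and Z.~Zhou, \emph{The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.

\bibitem[HH25]{HH25} A.~Hirschi and K.~Hugtenburg, \emph{Open-closed Deligne--Mumford field theories: geometric foundations}, arXiv:2501.04687.

\bibitem[HT11]{HT11} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[HT13]{HT13} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013).

\bibitem[Laz20]{Laz20} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. \textbf{13} (2020).

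\bibitem[Ler95]{Ler95} E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[Ler01]{Ler01} E.~Lerman, \emph{Contact cuts}, Israel J. Math. \textbf{124} (2001).

\bibitem[McL16]{McL16} M.~McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. \textbf{204} (2016).

\bibitem[McL20]{McL20} M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020).

\bibitem[Moh01]{Moh01} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001).

\bibitem[Oh97]{Oh97} Y.-G.~Oh, \emph{Gromov--Floer theory and disjunction energy of compact Lagrangian embeddings}, Math. Res. Lett. \textbf{4} (1997).

\bibitem[Pol01]{Pol01} L.~Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem[Rab24]{Rab24} M.~Rabah, \emph{Fukaya algebra over $\mathbb Z$}, arXiv:2411.14657.

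\bibitem[Rab26]{Rab26} M.~Rabah, \emph{A Lagrangian Floer theory over the integers and finite fields}, arXiv:2611.16410.

\bibitem[She26]{She26} E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.

\bibitem[Var80]{Var80} A.~N.~Varchenko, \emph{Contact structures and isolated singularities}, Moscow Univ. Math. Bull. \textbf{35} (1980).

\end{thebibliography}

\end{document}
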